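\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\makeatletter
\newtheorem*{rep@thm}{\rep@title}
\newenvironment{repthm}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@thm}}{\end{rep@thm}}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}

\title{Cone deformations that cannot reach the complete hyperbolic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kozai deformed the singular Sol structure on certain pseudo-Anosov mapping tori to hyperbolic cone structures, and asked whether the deformation continues to the complete structure. We show that it need not, in every genus at least two. For a generic pseudo-Anosov map the singular orbits are not even isotopic to a geodesic link. The same obstruction proves a conjecture of Parlak and Segerman on closed orbits of pseudo-Anosov flows. We also answer a question of Thurston: the cone angle along a simple closed geodesic in a closed hyperbolic 3-manifold cannot always be deformed from $2\pi$ to $0$.
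\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, and let $\phi:S\to S$ be an orientation-preserving pseudo-Anosov homeomorphism. Its mapping torus $M_\phi$ has two natural geometries. One is Thurston's hyperbolic structure. The other is a singular Sol structure, which can be read off from the invariant foliations of $\phi$. Its singular locus $\Sigma$ is the link of singular orbits of the suspension flow, and the angle around a $k$-pronged orbit is $k\pi$. One would like to join the two through hyperbolic cone structures on $(M_\phi,\Sigma)$, by lowering the cone angles from $k\pi$ to $2\pi$. Lowering them further to $0$ would give the complete structure on $M_\phi\setminus\Sigma$.

For torus bundles, Heusener, Porti, and Su\'arez \cite{HPS} carried out the whole deformation from Sol to the cusp. In higher genus, Kozai \cite{Kozai} showed that it can be started when the foliations are orientable and $1$ is not an eigenvalue of $\phi^*$ on $H^1(S)$, and asked whether it can be completed. The second stage, from $2\pi$ to $0$, makes sense for any simple closed geodesic in a closed hyperbolic 3-manifold. Thurston asked in the 1980s whether it is always possible (see \cite[Question 1.1]{Barreto}). Hodgson and Kerckhoff proved that it can always be started \cite{HK98}, and that it can be completed for short geodesics \cite{HK05}. Kojima \cite{Kojima} proved that it can be completed once the angles are at most $\pi$. Yoshida \cite{Yoshida} found cone structures along a link in a thickened torus that degenerate while angles less than $2\pi$ decrease, but they do not address Thurston's question.

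In this paper, we show that both stages can fail. The first result answers Kozai's question under his hypotheses.

\begin{repthm}{thm:sol}
For every $g\geq2$ there are infinitely many conjugacy classes of pseudo-Anosov maps $\phi$ with the following properties. The invariant foliations have $\phi$-invariant orientations, $1$ is not an eigenvalue of $\phi^*$, the link $\Sigma$ is a knot, and $(M_\phi,\Sigma)$ has no hyperbolic cone structure of angle $2\pi$. Hence no path of cone structures on $(M_\phi,\Sigma)$ joins those near Sol to the complete structure on either $M_\phi$ or $M_\phi\setminus\Sigma$.
\end{repthm}

This failure is typical, and it persists if the singular locus is allowed to pass through itself a bounded number of times. Call a link in a hyperbolic 3-manifold \textit{$n$-tangled} if it cannot be turned into a union of disjoint simple closed geodesics by isotopy and at most $n$ crossing changes.

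\begin{repthm}{thm:generic}
Fix $g\geq2$ and $n\geq0$.
\begin{enumerate}
\item Let $\mathcal C$ be the principal stratum of quadratic differentials in genus $g$, or a component of a stratum of abelian differentials with at least two zeros. Among the periodic orbits of the Teichm\"uller flow in $\mathcal C$ of period at most $R$, the proportion for which $\Sigma$ is $n$-tangled tends to $1$ as $R\to\infty$.
\item For almost every sample path $(\phi_j)$ of a simple random walk on the mapping class group, and for all large $j$, the map $\phi_j$ is pseudo-Anosov and its singular locus is $n$-tangled.
\end{enumerate}
\end{repthm}

The obstruction is a winding number. A geodesic of $\HH^3$ turns through an angle less than $\pi$ about any geodesic disjoint from it. A flow line that follows a closed orbit with non-real holonomy winds about that orbit at a definite rate. We arrange for two singular orbits to do this to each other by breaking up a zero of a flat structure. The passage from one example to generic ones follows the strategy that Futer, Taylor, and Worden \cite{FTW} used for veering triangulations.

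Parlak and Segerman \cite[Section 10]{PS} found by computer closed orbits of pseudo-Anosov flows that are not isotopic to their geodesics. They conjectured that every pseudo-Anosov flow on a hyperbolic 3-manifold, possibly drilled, has such orbits. The winding number proves this.

\begin{repthm}{thm:orbits}
Take a pseudo-Anosov flow on a closed oriented 3-manifold, and remove a finite, possibly empty, set of closed orbits. Suppose the resulting manifold $M$ is hyperbolic of finite volume. Then for every $n$, infinitely many closed orbits in $M$ are loxodromic and $n$-tangled.
\end{repthm}

Finally, we answer Thurston's question.

\begin{repthm}{thm:thurston}
For every $\eta>0$ there is a closed oriented hyperbolic 3-manifold $M$ with a simple closed geodesic $K$ such that, along every path of hyperbolic cone structures on $(M,K)$ starting at the smooth structure, the cone angle stays in $(2\pi-\eta,2\pi+\eta)$.
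\end{repthm}

Here $M$ is a Dehn filling of the three-component chain link, and $K$ comes from a geodesic with three double points on a thrice-punctured sphere. The filling opens the double points slightly. A first order computation shows that changing the cone angle in either direction closes one of them again.

\subsection{Outline}

Section \ref{sec:background} collects the facts we use about cone structures and Cannon--Thurston maps. Section \ref{sec:winding} defines the winding number, and Section \ref{sec:orbits} applies it to closed orbits. Section \ref{sec:singular} treats singular orbits and proves Theorems \ref{thm:sol} and \ref{thm:generic}. Section \ref{sec:example}, which is independent of Sections \ref{sec:winding}--\ref{sec:singular}, proves Theorem \ref{thm:thurston}.

\section{Background}\label{sec:background}

\subsection{Cone structures}\label{sec:cone}

Let $\Sigma$ be a link in a closed oriented 3-manifold $M$. A \textit{hyperbolic cone structure} on $(M,\Sigma)$ is a metric that is hyperbolic off $\Sigma$ and has the form
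\[
dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2
\]
near each component of $\Sigma$, with $\theta$ taken modulo the cone angle. If all angles are $2\pi$, it is a smooth hyperbolic metric in which $\Sigma$ is geodesic.

We take cone structures up to isotopy, with the usual topology \cite{CHK,HK98}. The structures near a given one are obtained by deforming the complement of a tube about $\Sigma$ and then extending over the tube. By the Ehresmann--Thurston principle, they are determined by their holonomy. We use two consequences.
\begin{enumerate}
\item[(C1)] Two paths of cone structures with the same initial point and the same holonomy coincide.
\item[(C2)] Along a compact path, the radius of the largest embedded tube about $\Sigma$ is bounded away from zero.
\end{enumerate}

\subsection{Kleinian groups}\label{sec:zariski}

We regard $\PSL(2,\C)$ as a real algebraic group. The Zariski closure of a subsemigroup is a subgroup. A non-elementary discrete subgroup that is not Zariski dense has its limit set in a circle. This applies in particular when $\tr^2$ is real on the subgroup. A loxodromic conjugate to $\zeta\mapsto\mu\zeta$ has \textit{multiplier} $\mu^{\pm1}$, and $\tr^2=\mu+2+\mu^{-1}$.

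\subsection{Cannon--Thurston maps}\label{sec:CT}

Let $\Q$ be the space of marked non-zero holomorphic quadratic differentials on $S$. Locally in $\Q$, we realize them as continuously varying singular flat structures on $S$. Write $\mathbb D=\tilde S\cup S^1$ for the compactified universal cover. Vertical and horizontal leaves in $\tilde S$ are taken to be maximal, so a leaf through a zero is a tree.

Let $\Q^\circ\subset\Q$ consist of the differentials with no closed vertical or horizontal geodesic, singular or not. Both foliations of such a differential define ending laminations.

\begin{thm*}[\cite{BCM,LS,Mj1,Mj2,MS}]
For $q\in\Q^\circ$ there is a doubly degenerate representation of $\pi_1(S)$ in $\PSL(2,\C)$, unique up to conjugacy, whose ordered ending laminations are given by the vertical and horizontal foliations of $q$. It admits a continuous equivariant map $\iota_q:S^1\to\hat\C$, and the following hold.
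\begin{enumerate}
\item Distinct points have the same image under $\iota_q$ exactly when they are ends of one vertical leaf or of one horizontal leaf.
\item If $q_j\to q$ in $\Q^\circ$, then $\iota_{q_j}\to\iota_q$ uniformly, after composing with M\"obius transformations.
\end{enumerate}
\end{thm*}

For (2), the representations converge algebraically by \cite{LS}. The limit has no parabolics, so they converge strongly \cite{Ohshika}, and strong convergence gives uniform convergence of Cannon--Thurston maps \cite{MS}. (By a diagonal argument, the last result is needed only for quasi-Fuchsian sequences.)

The uniqueness statement makes $\iota_q$ natural: an orientation-preserving homeomorphism taking the foliations of $q$ to the corresponding foliations of $q'$ takes $\iota_q$ to $\iota_{q'}$, up to a M\"obius transformation.

We write $q_\phi$ for any differential whose vertical and horizontal foliations are the stable and unstable foliations of $\phi$. Its representation is the fiber group of $M_\phi$. In $\tilde M_\phi=\HH^3$ the flow lines are uniform quasigeodesics. The flow line through $p\in\tilde S$ runs from the image under $\iota_{q_\phi}$ of the ends of the horizontal leaf of $p$ to the image of the ends of its vertical leaf \cite{CT}.

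\section{The winding number}\label{sec:winding}

View $\overline{\HH}=\HH^3\cup\hat\C$ as the closed upper half-space in $S^3$. A \textit{line} is a path $\ell:[-\infty,\infty]\to\overline\HH$ that sends $\R$ into $\HH^3$ and has distinct endpoints $\ell^\pm\in\hat\C$. Close it up to a loop $\hat\ell$ with a geodesic of the lower half-space. Disjointness of paths always includes their endpoints.

Choose a M\"obius coordinate $\zeta$ with $\zeta(\ell^-)=0$ and $\zeta(\ell^+)=\infty$. For a path $c$ in $\hat\C\setminus\{\ell^\pm\}$, let $\Delta(c)$ be the total change of $\arg\zeta$ along $c$. Orient $S^3$ so that $\Delta(c)=2\pi\lk(\hat\ell,c)$ when $c$ is closed.

Now let $\beta$ be a path in $\overline\HH$, disjoint from $\ell$, with endpoints $\beta^\pm\in\hat\C$. Choose $c$ with the same endpoints, let $\bar c$ be its reverse, and set
\[
W(\ell,\beta)=\Delta(c)+2\pi\lk(\hat\ell,\beta\bar c).
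\]
This does not depend on $c$. It is invariant under $\PSL(2,\C)$, it is additive under concatenation in $\beta$, and
\begin{equation}\label{eqn:cong}
W(\ell,\beta)\equiv\arg\zeta(\beta^+)-\arg\zeta(\beta^-)\pmod{2\pi}.
\end{equation}
Linking numbers are locally constant, so $W$ is continuous on disjoint pairs, for uniform convergence in the spherical metric. In particular, it is constant under homotopies through disjoint pairs that fix the endpoints.

Let $L$ be a link in a hyperbolic 3-manifold $M$ whose components are loxodromic. Their lifts to $\HH^3$ are lines. Define
\[
w(L)=\sup|W(\ell,\ell')|,
\]
where $\ell,\ell'$ range over pairs of disjoint lifts.

\begin{lem}\label{lem:tangled}
If $w(L)>(2n+1)\pi$, then $L$ is $n$-tangled. If $M$ is closed, $w(L)$ does not depend on the choice of hyperbolic metric.
\end{lem}

\begin{proof}
Suppose $\ell$ is the geodesic from $0$ to $\infty$ and $\ell'$ is a disjoint geodesic. Vertical projection homotopes $\ell'$, in the complement of $\ell$, to a straight segment in $\C\setminus\{0\}$. Hence $|W(\ell,\ell')|<\pi$, and a geodesic link has $w\leq\pi$.

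A homotopy of $L$ lifts to a homotopy with tracks of bounded diameter, which fixes the endpoints of the lifts. Thus isotopies preserve $w$. A crossing change in a ball $B$ changes $W(\ell,\ell')$ by $\pm2\pi$ for each lift of $B$ that has one strand on $\ell$ and the other on $\ell'$. A deck transformation relating two such lifts preserves $\{\ell,\ell'\}$. Its square fixes four points of $\hat\C$, so it is trivial. Hence a crossing change alters $w$ by at most $2\pi$.

If $M$ is closed, Mostow rigidity shows that the identifications of $\tilde M$ with $\HH^3$ given by two metrics differ, up to an isometry, by a homeomorphism at bounded distance from the identity. This extends by the identity to $S^3$, and so preserves $W$. Isometries preserve $|W|$.
\end{proof}

\section{Closed orbits of pseudo-Anosov flows}\label{sec:orbits}

Let $M=\HH^3/\Gamma$ and its flow be as in Theorem \ref{thm:orbits}. The flow is transitive, since otherwise there would be an essential torus disjoint from all closed orbits \cite{Mosher}.

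We recall some standard facts \cite{FM,BM}. The orbit space $\mathcal O$ of the lifted flow is a plane with two transverse singular foliations, which we call horizontal and vertical. In the drilled case, it is the universal cover of the usual orbit space minus a discrete set. A horizontal and a vertical leaf meet at most once. Stabilizers of points are cyclic. The \textit{periodic points}, those with non-trivial stabilizer, are dense, and no two of them lie on one leaf. A non-trivial element that fixes a regular point and its four half-leaves contracts one leaf towards that point and expands the other.

Let $R\cong[0,1]^2$ be a foliated rectangle in the regular part of $\mathcal O$. Let $\Gamma_R$ be the set of $h\in\Gamma$ that fix an interior point of $R$, preserve its half-leaves, and contract its horizontal leaf. By the facts above, $h\in\Gamma_R$ exactly when there are increasing embeddings $\alpha_h,\beta_h:[0,1]\to(0,1)$ with
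\begin{equation}\label{eqn:markov}
h(x,\beta_h(y))=(\alpha_h(x),y)\qquad\text{for all }x,y.
\end{equation}
So $\Gamma_R$ is a semigroup, with $\alpha_{hh'}=\alpha_h\alpha_{h'}$ and $\beta_{hh'}=\beta_{h'}\beta_h$. The iterates of $\alpha_h$ and of $\beta_h$ shrink $[0,1]$ to a point.

\begin{lem}\label{lem:dense}
Some $\Gamma_R$ is Zariski dense.
\end{lem}

\begin{proof}
Take two elements of $\Gamma_R$ with different fixed points. For high powers of them, the maps $\alpha$ have disjoint images, so these powers generate a free semigroup. Thus $\langle\Gamma_R\rangle$ is non-elementary.

If the lemma fails, the limit set of each $\langle\Gamma_R\rangle$ lies in a unique circle $C_R$. When $R'\subset R$ we have $\Gamma_{R'}\subset\Gamma_R$, and so $C_{R'}=C_R$. The regular part of $\mathcal O$ is connected, so $C_R$ is independent of $R$. It is then $\Gamma$-invariant, which is impossible for a lattice.
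\end{proof}

\begin{thm}\label{thm:orbits}
Take a pseudo-Anosov flow on a closed oriented 3-manifold, and remove a finite, possibly empty, set of closed orbits. Suppose the resulting manifold $M$ is hyperbolic of finite volume. Then for every $n$, infinitely many closed orbits in $M$ are loxodromic and $n$-tangled.
\end{thm}

\begin{proof}
By Lemma \ref{lem:dense}, some $\Gamma_R$ contains non-commuting loxodromics $a,b$ with non-real multipliers. Replace them by high powers, so that $\langle a,b\rangle$ is a Schottky group, $\alpha_a$ and $\alpha_b$ have disjoint images, and so do $\beta_a$ and $\beta_b$. We can keep the multiplier $\mu$ of $a$ non-real, because two consecutive powers of a non-real number are not both real.

Let $u=(u_i)\in\{a,b\}^\Z$ be eventually periodic in both directions. Put $h_0=1$ and $h_{i+1}=h_iu_i$ for $i\in\Z$, and define a point of $R$ by
\[
\{x(u)\}=\bigcap_{i\geq0}\alpha_{u_0}\cdots\alpha_{u_i}[0,1],\qquad
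\{y(u)\}=\bigcap_{i\geq1}\beta_{u_{-1}}\cdots\beta_{u_{-i}}[0,1].
\]
Lift $R$ to a compact transversal $D\subset\HH^3$. By Equation \eqref{eqn:markov}, the orbit over any point $(x(u),y)$ meets all the disks $h_iD$ with $i\geq0$. By compactness, its arcs between consecutive disks have uniformly bounded diameter. They therefore form a \textit{ray} converging to the point $u_0u_1\cdots$ of the Schottky limit set, uniformly in $y$ and $u$. Likewise the orbit over $(x,y(u))$ contains a ray converging to $u_{-1}^{-1}u_{-2}^{-1}\cdots$. The two rays over $(x(u),y(u))$ form a line $\ell_u$ that depends continuously on $u$. Shifting $u$ translates $\ell_u$ by an element of $\Gamma$. If $u$ is periodic, then up to a homotopy within its orbit, $\ell_u$ is a lift of a loxodromic closed orbit.

Let $\ell$ be the line of the constant word $a$. For $i,j\geq0$, let $\ell_{ij}$ be the line of
\[
\cdots bbb\,a^j\,.\,a^i\,bbb\cdots,
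\]
where the dot precedes $u_0$. It is disjoint from $\ell$. It lies over a point $(x_i,y_j)$, where $x_i=\alpha_a^i(x_0)$ and $y_j=\beta_a^j(y_0)$. Since $a\ell=\ell$ and $a\ell_{i,j+1}=\ell_{i+1,j}$, we can write
\[
W(\ell,\ell_{ij})=f(i+j).
\]

Consider the rectangle with opposite corners $(x_i,y_j)$ and $(x_{i+1},y_{j+1})$. It misses the fixed point of $a$, because $\alpha_a$ is increasing. The forward rays over each vertical side share an endpoint, and so do the backward rays over each horizontal side. Together with the lift of the rectangle to $D$, these rays form a singular disk in $\overline\HH$ that is disjoint from $\ell$. Its boundary is $\ell_{ij}\,\bar\ell_{i,j+1}\,\ell_{i+1,j+1}\,\bar\ell_{i+1,j}$. Hence
\[
f(i+j)-2f(i+j+1)+f(i+j+2)=0,
\]
and $f$ is affine. The lines $\ell_{10}$ and $\ell_{00}$ have the same backward endpoint, and $\ell_{10}^+=a\ell_{00}^+$. By Equation \eqref{eqn:cong}, the slope of $f$ is congruent to $\pm\arg\mu$, so it is non-zero.

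Fix $i\geq1$ with $|f(i)|>(2n+1)\pi$. Let $\gamma_k$ be the closed orbit of the periodic word with period $a^{2k}b^ka^ib^k$. As $k\to\infty$, one lift of $\gamma_k$ converges to $\ell$ and another converges to $\ell_{i0}$. So $w(\gamma_k)>(2n+1)\pi$ for large $k$, and Lemma \ref{lem:tangled} applies. The lifts of finitely many closed orbits cannot accumulate in $\mathcal O$, so infinitely many $\gamma_k$ are distinct.
\end{proof}

\section{Winding of the singular orbits}\label{sec:singular}

A fixed map has only finitely many singular orbits, so we must now vary the map. We first express the winding number in a form that makes sense for all $q\in\Q^\circ$.

For $z\in\tilde S$, let $e_q^+(z)$ be the image under $\iota_q$ of the ends of the vertical leaf through $z$. Define $e_q^-(z)$ in the same way from the horizontal leaf, and put $e_q^\pm=\iota_q$ on $S^1$. For $z,z'\in\tilde S$ we always have $e_q^+(z)\neq e_q^-(z')$. Also $e_q^+(z)=e_q^+(z')$ exactly when $z$ and $z'$ lie on one vertical leaf, and similarly for $e_q^-$.

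\begin{lem}\label{lem:continuity}
Suppose $q_j\to q$ in $\Q^\circ$, normalized so that $\iota_{q_j}\to\iota_q$, and $z_j\to z$ in $\mathbb D$. Then $e_{q_j}^\pm(z_j)\to e_q^\pm(z)$.
\end{lem}

\begin{proof}
We may assume $z_j\in\tilde S$. The vertical geodesics of the $q_j$ are uniform quasigeodesics for a fixed hyperbolic metric on $S$. If $z\in\tilde S$, vertical rays from $z_j$ subconverge to a vertical ray from $z$, together with their endpoints. If $z\in S^1$, a bi-infinite vertical geodesic through $z_j$ has an endpoint tending to $z$. In both cases, apply the uniform convergence of $\iota_{q_j}$. The horizontal case is the same.
\end{proof}

Given $p\in\tilde S$, let $\Delta_{q,p}$ be the change of argument in a M\"obius coordinate sending $e_q^-(p)$ to $0$ and $e_q^+(p)$ to $\infty$. A path $c$ in $\mathbb D$ is \textit{admissible} if it misses the closures of the two leaves through $p$. Equivalently, $e_q^+\circ c$ and $e_q^-\circ c$ both avoid $e_q^\pm(p)$. For such a path, set
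\[
\Omega_q(p,c)=\Delta_{q,p}(e_q^+\circ c)-\Delta_{q,p}(e_q^-\circ c).
\]
By Lemma \ref{lem:continuity}, admissibility is an open condition on $(q,p,c)$, and $\Omega$ is continuous.

\begin{lem}\label{lem:open}
Let $p,p'\in\tilde S$ be zeros of $q\in\Q^\circ$. Let $c$ be an admissible path from $S^1$ to $p'$ with $|\Omega_q(p,c)|>C$. Then $q$ has a neighborhood $U$ in $\Q$ such that $w(\Sigma)>C$ for every pseudo-Anosov $\phi$ with $q_\phi\in U$.
\end{lem}

\begin{proof}
Nearby differentials have zeros near $p$ and $p'$. By continuity of $\Omega$, it suffices to show that $w(\Sigma)\geq|\Omega_q(p,c)|$ when $q=q_\phi$.

Let $\ell_z$ be the flow line through $z\in\tilde S$, and let $\ell_z$ be the constant path at $\iota_q(z)$ for $z\in S^1$. Its endpoints are $e_q^\pm(z)$. The flow lines are uniform quasigeodesics, so $\ell_z$ depends continuously on $z\in\mathbb D$. Thus $W(\ell_p,\ell_{c(t)})$ is continuous in $t$ and starts at $0$. By Equation \eqref{eqn:cong}, it ends at $W(\ell_p,\ell_{p'})=\Omega_q(p,c)$.
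\end{proof}

\subsection{A singular orbit with non-real holonomy}

Let $E$ be a torus, with $\pi_1(E\setminus\{0\})$ freely generated by $a,b$. The automorphism
\[
\Phi(a)=aba^2,\qquad\Phi(b)=ba^2
\]
fixes the peripheral element $\kappa=aba^{-1}b^{-1}$. It is induced by a linear map $A$ of trace $4$. Write $E=\R^2/\Lambda$ so that $A=\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda=2+\sqrt3$. Scale $\Lambda$ so that the disk of radius $2$ about $0$ embeds in $E$.

Let $m=2g-1$, and let $X\to E$ be a cover of degree $m$ that is totally branched over $0$ and unbranched elsewhere. Then $X$ is a translation surface of genus $g$ with one zero. Call its quadratic differential $q_0$. The space $\tilde X$ is the universal cover of the orbifold $E$ with a cone point of order $m$, whose group is $\Pi=\langle a,b\mid\kappa^m\rangle$. Let $p\in\tilde X$ be the fixed point of $\kappa$, and let $T$ be the lift of $A$ that induces $\Phi$.

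Some power $T^r$ normalizes $\pi_1(X)$ and descends to a pseudo-Anosov map $\phi_0$ of $X$. The group $\Pi\rtimes\langle T\rangle$ contains $\pi_1(M_{\phi_0})$ with finite index and has no non-trivial finite normal subgroup. By Mostow rigidity it embeds as a lattice in $\PSL(2,\C)$, and the maps $e_{q_0}^\pm$ are equivariant under it.

\begin{lem}\label{lem:twist}
The map $T$ fixes $p$ and every prong at $p$. Its multiplier $\mu$ is not real.
\end{lem}

\begin{proof}
First lift $A$, by the lift inducing $\Phi$, to the universal cover $\HH^2$ of $E\setminus\{0\}$. Put the fixed point of $\kappa$ at $\infty$. The horizontal prongs issuing from $\infty$ end at a discrete $\kappa$-invariant subset of $\R$, which the lift shifts by some number of places. The positive infinite word $\lim\Phi^j(a)$ is fixed by $\Phi$ and differs from $\kappa^{\pm\infty}$, so it gives a fixed point in $\R$. Hence the shift is zero, which proves the first claim.

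Now choose matrices in $\SL(2,\C)$ for $a,b,T$. Since $\Phi(ab^{-1})=a$, we can choose the sign of $b$ so that
\[
Tab^{-1}T^{-1}=a,\qquad TbT^{-1}=\varepsilon\,ba^2,\qquad TaT^{-1}=\varepsilon\,aba^2,
\]
with $\varepsilon=\pm1$. Put $x=\tr a$, $y_j=\tr ba^j$, and $y=y_0$. Then $y_{j-1}+y_{j+1}=xy_j$, and the relations above give $y_{-1}=x$, $y_2=\varepsilon y$, and $y_3=\varepsilon x$. Therefore
\[
y_1=xy_2-y_3=\varepsilon(xy-y_{-1})=\varepsilon y_1.
\]
As $ba$ has infinite order, $y_1\neq0$, so $\varepsilon=1$. From $y_1=x(y-1)$ and $xy_1=2y$ we get
\begin{equation}\label{eqn:trace}
x^2(y-1)=2y.
\end{equation}
Every trace in $\langle a,b\rangle$ is an integer polynomial in $x,y,y_{-1}$ that changes at most by a sign when $a$ is replaced by $-a$. So every squared trace lies in $\Z[x^2,y]$. The limit set of $\Pi$ is the whole sphere, and Section \ref{sec:zariski} with Equation \eqref{eqn:trace} shows that $y$ is not real.

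Let $k=\tr\kappa+2=2x^2+y^2-x^2y$. Since $\kappa$ is elliptic, $0<k<4$. Equation \eqref{eqn:trace} gives $x^2-k=y(2-y)$. Conjugate so that $\kappa=\operatorname{diag}(\omega,\omega^{-1})$. Then $T$, which commutes with $\kappa$, is also diagonal. From $\tr(a^{-1}\kappa)=\tr a$ we get $a_{11}=\omega a_{22}$. Hence $a_{11}a_{22}=x^2/k$ and $a_{12}a_{21}=y(2-y)/k$. Finally, $b=T^{-1}a^{-1}Ta$, so
\[
y=2a_{11}a_{22}-(\mu+\mu^{-1})a_{12}a_{21}=2+(2-\mu-\mu^{-1})\frac{y(2-y)}k.
\]
Thus $\mu+\mu^{-1}=2+k/y$, which is not real.
\end{proof}

\subsection{Breaking up the zero}

We use the surgery of \cite{KZ,EMZ}. Write $m=m_1+m_2-1$ with $m_1,m_2\geq2$, and let $v=(v_1,v_2)\in[0,\delta]^2$ for a small $\delta$. Slit $X$ along the $2m$ segments with displacement $\pm v/2$ that issue from the zero. The resulting boundary has $2m$ straight sides, each a copy of $[-v/2,v/2]$. Its vertices are the tips $V_1,\dots,V_{2m}$ of the slits. We number them cyclically and continuously in $v$, with the odd tips over $v/2$.

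Fold together the two sides at each of
\[
V_2,V_4,\dots,V_{2m_1-2}\qquad\text{and}\qquad V_{2m_1+1},V_{2m_1+3},\dots,V_{2m-1},
\]
and glue the two remaining sides to each other. The result is a translation surface $X_v$ that covers $E$, branched over $\pm v/2$. It has zeros of angles $2\pi m_1$ and $2\pi m_2$, and the preimage of $[-v/2,v/2]$ is a tree. We put $X_0=X$. The surgery takes place in a small disk, so it gives a continuous family $q_v\in\Q$.

In the lift of this disk containing $p$, let $p_v$ and $p_v'$ be the zeros over $-v/2$ and $v/2$. Let $h_v:[0,1]\to\tilde X_v$ be the horizontal unit segment that leaves $p_v'$ to the right from the tip $V_1$. The translation structure gives global functions $(x,y)$ on $\tilde X_v$, with
\begin{equation}\label{eqn:coords}
(x,y)(p_v)=-v/2,\qquad(x,y)(h_v(t))=v/2+(t,0).
\end{equation}
Put $\nu=\lambda^r$ and $B=A^r$. By Lemma \ref{lem:twist}, $\phi_0$ respects the numbering of the tips. So if $v,Bv\in[0,\delta]^2$, it induces an affine map $X_v\to X_{Bv}$, with a lift satisfying
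\begin{equation}\label{eqn:affine}
p_v\mapsto p_{Bv},\qquad h_v(t)\mapsto h_{Bv}(\nu t)\quad(0\leq t\leq\nu^{-1}).
\end{equation}

\begin{prop}\label{prop:open}
For every $C$ there are arbitrarily small $v\in(0,\delta)^2$ such that $q_v$ has a neighborhood $U\subset\Q$ with the following property: $w(\Sigma)>C$ for every pseudo-Anosov $\phi$ with $q_\phi\in U$.
\end{prop}

\begin{proof}
Choose small $s_1,s_2>0$ such that $s_i$ is not the $i$th coordinate of a point of $\Lambda$. Consider the compact set
\[
\mathcal V=\bigl(\{0\}\cup\{\nu^{-j}s_1\}_{j\geq0}\bigr)\times\bigl(\{0\}\cup\{\nu^{-j}s_2\}_{j\geq0}\bigr).
\]
The vertical and horizontal directions on $E$ are irrational. For $v\in\mathcal V$, the choice of $s_i$ shows that a vertical or horizontal saddle connection of $X_v$ can lie only in the tree over $[-v/2,v/2]$. Hence $q_v\in\Q^\circ$.

For a closed interval $I\subset[0,1]$, let
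\[
G(v;I)=\Delta_{q_v,p_v}(e_{q_v}^+\circ h_v|_I).
\]
The function $x$ is constant on vertical leaves. So by Equation \eqref{eqn:coords}, $G$ is defined whenever $v_1>0$ or $0\notin I$. It is continuous in $v\in\mathcal V$ there, by Lemma \ref{lem:continuity}. Equation \eqref{eqn:affine} and naturality give $G(v;I)=G(Bv;\nu I)$ whenever both sides are defined.

At $v=0$ we can use $T$ itself, which gives
\[
G(0;[\nu^{-1},1])=r\,G(0;[\lambda^{-1},1]).
\]
The map $T$ fixes $e_{q_0}^\pm(p)$ and takes $h_0(\lambda^{-1})$ to $h_0(1)$. So $G(0;[\lambda^{-1},1])\equiv\pm\arg\mu$ modulo $2\pi$. By Lemma \ref{lem:twist}, the number $\alpha=G(0;[\nu^{-1},1])$ is non-zero.

Let $v^n=(\nu^{-n}s_1,s_2)$. Cutting $[0,1]$ at the powers of $\nu^{-1}$, we obtain
\[
G(v^n;[0,1])=G\bigl((s_1,\nu^{-n}s_2);[0,1]\bigr)+\sum_{j=0}^{n-1}G\bigl((\nu^{j-n}s_1,\nu^{-j}s_2);[\nu^{-1},1]\bigr).
\]
The first term converges as $n\to\infty$. The summands are uniformly bounded, and all but a bounded number of them are within any prescribed distance of $\alpha$. Hence
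\[
G(v^n;[0,1])=n\alpha+o(n).
\]

It remains to connect $h_{v^n}(1)$ to $S^1$. For $v^\infty=(0,s_2)$, take a geodesic ray from $h_{v^\infty}(1)$ that always travels in the direction $(1,1)$. Both $x$ and $y$ increase without bound along it. It therefore misses the leaves through $p_{v^\infty}$ and is not asymptotic to them, so its closure is admissible. Perturb its reverse to paths from $S^1$ to $h_{v^n}(1)$ that converge to it. For large $n$ these are admissible, and $\Omega$ is bounded on them.

Follow each such path by the reverse of $h_{v^n}$, along which $e^-$ is constant. By Equation \eqref{eqn:coords}, this gives an admissible path $c_n$ from $S^1$ to $p'_{v^n}$, and
\[
\Omega_{q_{v^n}}(p_{v^n},c_n)=-n\alpha+o(n).
\]
Take $n$ large and apply Lemma \ref{lem:open}.
\end{proof}

We can now prove the first two theorems of the introduction.

\begin{thm}\label{thm:sol}
For every $g\geq2$ there are infinitely many conjugacy classes of pseudo-Anosov maps $\phi$ with the following properties. The invariant foliations have $\phi$-invariant orientations, $1$ is not an eigenvalue of $\phi^*$, the link $\Sigma$ is a knot, and $(M_\phi,\Sigma)$ has no hyperbolic cone structure of angle $2\pi$. Hence no path of cone structures on $(M_\phi,\Sigma)$ joins those near Sol to the complete structure on either $M_\phi$ or $M_\phi\setminus\Sigma$.
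\end{thm}

\begin{proof}
Let $X$ be the staircase cover, in which $a$ and $b$ permute the sheets $\Z/m$ by $i\mapsto-i$ and $i\mapsto1-i$. Their commutator is an $m$-cycle, as required. Rotating each of the $m$ parallelograms about its center defines an involution $J$ with $m+3=2g+2$ fixed points. So $J$ is hyperelliptic and acts as $-1$ on homology. Take $m_1=m_2=g$. Then $J$ shifts the tips by $m$ places and respects the gluing. It acts on $X_v$ and exchanges the two zeros.

Take $U$ from Proposition \ref{prop:open} with $C=\pi$. Choose $v\in\mathbb Q\Lambda\cap(0,\delta)^2$ with $q_v$ in the interior of $U$. Let $H$ be the group of affine automorphisms of $X_v$ that fix both zeros and act trivially on $H_1(X_v;\Z/3)$. Since $X_v$ is branched over torsion points of $E$, the derivatives of elements of $H$ include a finite index subgroup of $\SL(\Lambda)$.

In particular, some $\psi_1\in H$ has derivative a positive power of $A$. The derivatives also include $I+jN$ for all $j\in\Z$, where $N\neq0$ is nilpotent and its kernel is a lattice direction. That kernel is not a coordinate axis, so $N_{11}\neq0$. Hence some $\psi_2\in H$ has a derivative with negative upper left entry. Set
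\[
\phi_j=J\psi_1^j\psi_2\psi_1^j.
\]
The trace of the derivative of $\phi_j$ tends to $+\infty$, and its eigendirections tend to the coordinate axes. So for large $j$, the map $\phi_j$ is pseudo-Anosov, preserves orientations of its foliations, and has $q_{\phi_j}\in U$. The dilatations tend to infinity. Since $\phi_j$ exchanges the zeros, $\Sigma$ is a knot. Since it acts as $-1$ on homology modulo $3$, it does not have $1$ as an eigenvalue.

By Lemma \ref{lem:tangled}, $\Sigma$ is not geodesic in any hyperbolic metric, so there is no cone structure of angle $2\pi$. The structures near Sol have angle near $2\pi g$. A path from them to angle $2\pi$, or towards angle $0$, would contain a structure of angle $2\pi$.
\end{proof}

\begin{thm}\label{thm:generic}
Fix $g\geq2$ and $n\geq0$.
\begin{enumerate}
\item Let $\mathcal C$ be the principal stratum of quadratic differentials in genus $g$, or a component of a stratum of abelian differentials with at least two zeros. Among the periodic orbits of the Teichm\"uller flow in $\mathcal C$ of period at most $R$, the proportion for which $\Sigma$ is $n$-tangled tends to $1$ as $R\to\infty$.
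\item For almost every sample path $(\phi_j)$ of a simple random walk on the mapping class group, and for all large $j$, the map $\phi_j$ is pseudo-Anosov and its singular locus is $n$-tangled.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:open} with $C=(2n+1)\pi$, taking $U$ open. We first arrange that $U$ meets $\mathcal C$. This is automatic for the principal stratum, which is dense.

Let $\mathcal C$ be a component of $\mathcal H(k_1,\dots,k_d)$ with $d\geq2$. We use three facts from \cite{KZ} (see also \cite{Zorich}).
\begin{itemize}
\item The closure of $\mathcal C$ contains a component of $\mathcal H(2g-2)$.
\item That component contains a surface with a single horizontal cylinder.
\item Near any point of $\mathcal H(2g-2)$, the stratification is modeled on that of polynomials of degree $2g-2$ by multiplicities of roots. In particular, each stratum is connected there.
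\end{itemize}
Give the cylinder height $1$ and twist $0$, and give its $2g-1$ saddle connections length $1$. After a linear change of coordinates, this is a cover $X\to E$ of the kind considered above. Take $m_1=k_1+1$. The local model shows that $X_v$ lies in the closure of $\mathcal C$ for small $v$. Thus $U$ contains squares of differentials in $\mathcal C$.

Let $U'$ be the union of the unit area Teichm\"uller orbits in $\mathcal C$ that meet $U$, up to scale and marking. It is open, invariant, and non-empty. By ergodicity, it has full Masur--Veech measure. Let $P(R)$ be the number of periodic orbits of period at most $R$. By \cite{Ham,EMR}, the sum of the length measures on these orbits, divided by $RP(R)$, converges weakly to the Masur--Veech probability measure. So the mass it gives to $U'$ tends to $1$. Each orbit has mass at most $1/P(R)$, so the proportion of orbits lying in $U'$ tends to $1$. Lemma \ref{lem:tangled} now gives (1).

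In particular, there is a pseudo-Anosov $\psi$ in the principal stratum with $q_\psi\in U$. Gadre and Maher \cite[proof of Theorem 1.1]{GM} show the following (see also \cite{FTW}). Almost surely, $\phi_j$ is pseudo-Anosov for large $j$, and its Teichm\"uller axis fellow travels a translate of the axis of $\psi$, at a fixed distance, for a length tending to infinity. Translate the midpoints of these segments into a compact set. Every limit of the translated axes is then at bounded distance from the axis of $\psi$. The foliations of $\psi$ are uniquely ergodic, so the limit has the same foliations and equals that axis. Hence for all large $j$, a conjugate of $\phi_j^{\pm1}$ has a differential in $U$. This proves (2).
\end{proof}

\section{A three-crossing example}\label{sec:example}

Let $Y$ be the complement of the alternating three-component chain link, which is hyperbolic \cite{Thurston}. Each component bounds a disk that meets the other two once each. By \cite{Adams}, $Y$ therefore contains an embedded totally geodesic thrice-punctured sphere $P$, with one puncture in each cusp. Its group is generated by
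\[
a=\begin{bmatrix}1&2\\0&1\end{bmatrix},\qquad b=\begin{bmatrix}1&0\\2&1\end{bmatrix},
\]
and its peripheral curves are $a$, $b$, and $ab^{-1}$.

Let $\gamma\subset P$ be the closed geodesic of $c=a^3b$, and let $L$ be its length. Since $\tr c=14$, we have $\cosh(L/2)=7$ and $\sinh(L/2)=2\sqrt{12}$. The axis $\ell$ of $c$ is
\[
s\mapsto3+\sqrt{12}\,(\tanh s+i\operatorname{sech}s).
\]
For $j=1,2,3$, it crosses $a^j\ell$ at parameter $s_j$ on $\ell$ and $-s_j$ on $a^j\ell$, with angle $\vartheta_j$, where
\begin{equation}\label{eqn:angles}
\tanh s_j=\sin\frac{\vartheta_j}2=\frac j{\sqrt{12}},\qquad0<s_1<s_2<s_3<\frac L2.
\end{equation}
The class $a^3b$ is represented by a curve with three double points, which spirals three times around one puncture and once around another. Geodesics minimize self-intersection, so the three crossings above are all the self-intersections of $\gamma$, and they are distinct double points.

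Let $K\subset P\times[-1,1]\subset Y$ be the knot obtained by resolving them with the signs
\[
(\sigma_1,\sigma_2,\sigma_3)=(-1,1,1),
\]
where $\sigma_j=1$ means that the strand through $s_j$ passes over the strand through $-s_j$. Let $\rho_0$ be the representation of $\pi_1(Y\setminus K)$ induced by the holonomy of $Y$. Let $\N$ be a small compact neighborhood of $\rho_0$ in the space of conjugacy classes of representations. We use the following continuous data on $\N$.

\begin{itemize}
\item Each peripheral subgroup of $K$ has an axis, that of its longitude. The meridian acts on it as a screw motion, with complex rotation angle $2\pi-\epsilon$, where $\epsilon$ is near $0$.
\item The short vertical arc at the $j$th crossing determines a pair of axes. Let $D_j$ be their signed distance, positive when the strand through $s_j$ is above the other.
\item Let $u_1,u_2,u_3$ be the complex lengths of the three peripheral curves of $P$. Let $v_i$ be the complex length of a dual curve in the $i$th cusp. The pair $(u_i,v_i)$ is defined up to sign, and $v_i=\tau u_i$ for some $\tau$ near the cusp shape $\tau_i\notin\R$ \cite{Thurston}.
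\end{itemize}
A representation with $\epsilon=0$ factors through $\pi_1(Y)$. By local rigidity of $Y$, we may assume that $\rho_0$ is the only point of $\N$ with $\epsilon=u_1=u_2=u_3=0$.

\begin{lem}\label{lem:realize}
Let $\N$ be sufficiently small, and let $M$ be the Dehn filling of $Y$ along slopes $(p_i,q_i)$. Suppose $\rho\in\N$ satisfies
\begin{equation}\label{eqn:filling}
p_iu_i+q_iv_i=\pm2\pi\sqrt{-1}\qquad(i=1,2,3),
\end{equation}
that $\epsilon$ is real, and that $\sigma_jD_j>0$ for all $j$. Then $\rho$ is the holonomy of a cone structure $C(\rho)$ on $(M,K)$ of angle $2\pi-\epsilon$, depending continuously on $\rho$. For each $j$, it contains a geodesic arc of length $|D_j|$ that is orthogonal to $K$ at both ends.
\end{lem}

\begin{proof}
Around the $j$th double point, take the four points of $\gamma$ at a small distance $r$. They span a rectangle $Q_j\subset P$. Extend these points to a fine, locally finite net in $Y$ with no other point in the closed $r$-balls about the double points. Arrange also that consecutive net points along the rest of $\gamma$ span diameters of closed balls containing no further net point. In the Delaunay decomposition of the net, each $Q_j$ is a 2-cell, and the rest of $\gamma$ lies in the 1-skeleton.

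Triangulate the other 2-cells. As a face of the 3-cell above it, divide $Q_j$ by the diagonal that is to pass over. As a face of the 3-cell below it, divide $Q_j$ by the other diagonal. Insert a flat tetrahedron $\Theta_j$ between the two, and cone each 3-cell from an interior point. This is a triangulation of $Y$ with $K$ in its 1-skeleton. All its tetrahedra are geodesic, and all except the $\Theta_j$ are positively oriented.

Now place the vertices of a large compact subcomplex $\rho$-equivariantly, near their original positions and continuously in $\rho$. Put the vertices of $K$ on the corresponding axes. This is possible because $\epsilon$ is real, so the meridians fix their axes pointwise. The positively oriented tetrahedra stay positively oriented. The tetrahedron $\Theta_j$ has opposite edges on the two axes that define $D_j$. It becomes positively oriented exactly when $\sigma_jD_j>0$, and it contains the common perpendicular of these axes.

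The angle sums around edges are close to $2\pi$. The holonomy then forces them to be $2\pi$ off $K$ and $2\pi-\epsilon$ along $K$. So the tetrahedra glue to a cone structure. Near three horospherical tori, this is a small deformation of the complete structure. By Equation \eqref{eqn:filling}, it extends over the filling solid tori as in Thurston's Dehn surgery theorem \cite{Thurston}.
\end{proof}

\begin{lem}\label{lem:fillings}
There are closed hyperbolic Dehn fillings $M_n$ of $Y$, with all slopes tending to infinity, whose holonomies $\rho_n\to\rho_0$ satisfy $\sigma_jD_j(\rho_n)>0$ for $j=1,2,3$.
\end{lem}

\begin{proof}
For a representation of $\pi_1(Y)$, the axes at the $j$th crossing are those of $c$ and $a^jca^{-j}$. Their complex angle $\vartheta$ satisfies
\[
\sin^2\frac\vartheta2=f_j:=\frac{\tr[c,a^j]-2}{\tr^2c-4}.
\]
Its imaginary part is $\pm D_j$. The sign is the same for all $j$, because $\ell$ crosses each $a^j\ell$ in the same sense. We may therefore assume that $D_j$ has the sign of $\operatorname{Im}f_j$; in the other case, replace the vector $\xi$ below by $-\xi$.

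Put $(x,y,z)=(\tr a,\tr b,\tr ab^{-1})$, which is near $(2,2,-2)$. The Cayley--Hamilton theorem gives
\[
f_2=x^2f_1,\qquad f_3=(x^2-1)^2f_1.
\]
When $x=2$ we have $f_1=(y-z)^2/((4y-3z)^2-4)$. So $dx$ and $df_1$ are independent at $(2,2,-2)$. Choose $\xi\in\C^3$ with $dx(\xi)=2\sqrt{-1}$ and $d\log f_1(\xi)=-\sqrt{-1}$. Then
\[
\bigl(d\log f_1(\xi),\,d\log f_2(\xi),\,d\log f_3(\xi)\bigr)=\sqrt{-1}\,\bigl(-1,\,1,\,\tfrac{13}3\bigr).
\]
Perturb $\xi$ so that no coordinate vanishes.

For long fillings we have $u_i^2\sim-4\pi^2/(p_i+q_i\tau_i)^2$, and
\[
(x,y,z)=(2,2,-2)+\tfrac14(u_1^2,u_2^2,-u_3^2)+O(|u|^4).
\]
We can choose coprime pairs $(p_i,q_i)$, depending on $n$, so that the three numbers $(p_i+q_i\tau_i)/n$ have any prescribed non-zero limits. Hence we can arrange that $(x,y,z)=(2,2,-2)+n^{-2}\xi+o(n^{-2})$. Then $\operatorname{Im}f_j$ has sign $\sigma_j$ for large $n$.
\end{proof}

By Lemma \ref{lem:realize} with $\epsilon=0$, the knot $K$ is a simple closed geodesic in $M_n$. Next we compute the effect of the cone angle while the cusps stay complete.

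\begin{lem}\label{lem:firstorder}
There are constants $c_1,c_3$ with $c_1c_3>0$ such that, for $\rho\in\N$ with $u_1=u_2=u_3=0$ and $\epsilon$ real,
\[
D_1=c_1\epsilon+O(\epsilon^2),\qquad D_3=c_3\epsilon+O(\epsilon^2).
\]
\end{lem}

\begin{proof}
The peripheral curves of $P\times\{1\}$ are parabolic. So we can conjugate $\rho$ to agree with $\rho_0$ on the group of this surface. Lift the diagram of $K$ to the plane $\tilde P$. Descending vertically from $\tilde P\times\{1\}$ to an arc of the diagram determines a peripheral subgroup of $K$, and hence an axis. This assignment is equivariant under $\langle a,b\rangle$. By the Wirtinger relation, the axis of a strand changes at an undercrossing by a rotation about the axis of the overpassing arc. The angle is $\pm\epsilon$, according to the sign of the crossing.

There are three undercrossings in a period of $\ell$. So the axis of an arc on $\ell$ is invariant under $c^{-1}R_3R_2R_1$, where the $R_i$ are these rotations. It follows that the axis is within $O(\epsilon)$ of $\ell$. Up to errors $O(\epsilon^2)$, we may then take the $R_i$ to be rotations about lifts of $\gamma$.

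With the same error, the height of the successive axes above the plane $\tilde P$ is a continuous $L$-periodic function $h(s)$. It satisfies the Jacobi equation $h''=h$ between undercrossings. Consider an undercrossing with unit tangents $t_{\rm over}$ and $t_{\rm under}$. Up to an overall sign, the rotation changes $t_{\rm under}$ by $\epsilon\,t_{\rm over}\times t_{\rm under}$ times the sign of the crossing. That sign is also the sign of the normal component of the cross product. So $h'$ jumps by $\epsilon'\sin\vartheta_k$ at the $k$th undercrossing, where $\epsilon'=\pm\epsilon$ is independent of $k$.

The $k$th undercrossing is at $s=-\sigma_ks_k$. Put $d(s)=h(s)-h(-s)$. Then $D_j=d(s_j)+O(\epsilon^2)$, and on $[0,L/2]$ we have
\[
-d''+d=\epsilon'\sum_{k=1}^3\sigma_k\sin\vartheta_k\,\delta_{s_k},\qquad d(0)=d(L/2)=0.
\]
Solving with the Green's function gives
\[
d(s_j)=\frac{\epsilon'}{\sinh(L/2)}\sum_{k=1}^3\sigma_k\sin\vartheta_k\,\sinh\bigl(\min(s_j,s_k)\bigr)\sinh\bigl(\tfrac L2-\max(s_j,s_k)\bigr).
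\]
By Equation \eqref{eqn:angles}, $\sin\vartheta_k=2\tanh s_k/\cosh s_k$, so
\[
\sin\vartheta_k\sinh\bigl(\tfrac L2-s_k\bigr)=\frac{k(24-7k)}6,\qquad\sin\vartheta_k\sinh s_k=\frac{k^2}6.
\]
Therefore
\begin{align*}
d(s_1)&=\epsilon'\,\frac{\sinh s_1}{\sinh(L/2)}\cdot\frac{-17+20+9}6,\\
d(s_3)&=\epsilon'\,\frac{\sinh(L/2-s_3)}{\sinh(L/2)}\cdot\frac{-1+4+9}6.
\end{align*}
Both coefficients of $\epsilon'$ are positive.
\end{proof}

\begin{thm}\label{thm:thurston}
For every $\eta>0$ there is a closed oriented hyperbolic 3-manifold $M$ with a simple closed geodesic $K$ such that, along every path of hyperbolic cone structures on $(M,K)$ starting at the smooth structure, the cone angle stays in $(2\pi-\eta,2\pi+\eta)$.
\end{thm}

\begin{proof}
We show that $(M_n,K)$ works for large $n$. Decrease $\eta$ so that no point of the frontier of $\N$ has $|\epsilon|,|u_1|,|u_2|,|u_3|$ all at most $\eta$. Suppose that for infinitely many $n$ there is a path $C_t$, starting at $C(\rho_n)$, along which the angle reaches $2\pi\pm\eta$. Stop each path when this first happens, and pass to a subsequence on which the sign is constant.

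While the holonomy $\rho_{n,t}$ of $C_t$ lies in $\N$, Equation \eqref{eqn:filling} persists by continuity. Thus $u_i\to0$ as $n\to\infty$, uniformly in $t$. Also $\epsilon$ is real and $|\epsilon|\leq\eta$. So for large $n$ the holonomy never reaches the frontier of $\N$.

As long as $\sigma_jD_j(\rho_{n,t})>0$ for all $j$, property (C1) gives $C_t=C(\rho_{n,t})$. If some $D_j$ tended to $0$, then by Lemma \ref{lem:realize} the tube radius of $K$ would tend to $0$, contrary to (C2). Hence $D_1<0<D_3$ along the whole path.

Now fix a small $\epsilon\neq0$ that all the paths attain, and let $n\to\infty$. The corresponding holonomies subconverge to a point of $\N$ with this value of $\epsilon$, with $u_1=u_2=u_3=0$, and with $D_1\leq0\leq D_3$. But Lemma \ref{lem:firstorder} gives $D_1D_3>0$ when $\epsilon$ is small enough. This is a contradiction.
\end{proof}

\section{Discussion}

For the knots in Theorem \ref{thm:sol}, there are cone structures with angles just below $2\pi g$ by \cite{Kozai}, and with angles near $0$ by the Dehn surgery theorem. The set of cone angles is therefore disconnected. In particular, the set of generalized Dehn surgery coefficients of hyperbolic structures on $M_\phi\setminus\Sigma$ is not star-shaped about the complete structure.

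The assumption of two zeros in Theorem \ref{thm:generic} cannot simply be dropped. In the hyperelliptic component of $\mathcal H(2g-2)$, the singular orbit is fixed pointwise by an involution of $M_\phi$, and hyperbolization of the quotient orbifold makes it geodesic. We do not know what happens in the other components of the minimal stratum. We have also not treated generic maps of punctured surfaces.

Theorem \ref{thm:thurston} concerns only the cone structures connected to the smooth one. It does not decide whether a cone structure with angles at most $2\pi$ is determined by its angles. Finally, both of our obstructions concern the position of the singular locus rather than the holonomy. It would be interesting to know whether the deformations can be continued in a natural way if the singular locus is allowed to become a graph when two strands meet.

\begin{thebibliography}{99}

\bibitem{Adams} C. Adams, \emph{Thrice-punctured spheres in hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. \textbf{287} (1985).

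\bibitem{Barreto} A. Paiva Barreto, \emph{Deformations of hyperbolic cone-structures: study of the collapsing case}, arXiv:1201.2923.

\bibitem{BM} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem{BCM} J. Brock, R. Canary, and Y. Minsky, \emph{The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. \textbf{176} (2012).

\bibitem{CT} J. Cannon and W. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007).

\bibitem{CHK} D. Cooper, C. Hodgson, and S. Kerckhoff, \emph{Three-dimensional orbifolds and cone-manifolds}, MSJ Memoirs \textbf{5}, 2000.

\bibitem{EMZ} A. Eskin, H. Masur, and A. Zorich, \emph{Moduli spaces of abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES \textbf{97} (2003).

\bibitem{EMR} A. Eskin, M. Mirzakhani, and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

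\bibitem{FM} S. Fenley and L. Mosher, \emph{Quasigeodesic flows in hyperbolic 3-manifolds}, Topology \textbf{40} (2001).

\bibitem{FTW} D. Futer, S. Taylor, and W. Worden, \emph{Random veering triangulations are not geometric}, Groups Geom. Dyn. \textbf{14} (2020).

\bibitem{GM} V. Gadre and J. Maher, \emph{The stratum of random mapping classes}, Ergodic Theory Dynam. Systems \textbf{38} (2018).

\bibitem{Ham} U. Hamenst\"adt, \emph{Bowen's construction for the Teichm\"uller flow}, J. Mod. Dyn. \textbf{7} (2013).

\bibitem{HPS} M. Heusener, J. Porti, and E. Su\'arez, \emph{Regenerating singular hyperbolic structures from Sol}, J. Differential Geom. \textbf{59} (2001).

\bibitem{HK98} C. Hodgson and S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. \textbf{48} (1998).

\bibitem{HK05} C. Hodgson and S. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. \textbf{162} (2005).

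\bibitem{Kojima} S. Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. \textbf{49} (1998).

\bibitem{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

\bibitem{Kozai} K. Kozai, \emph{Hyperbolic structures from Sol on pseudo-Anosov mapping tori}, Geom. Topol. \textbf{20} (2016).

\bibitem{LS} C. Leininger and S. Schleimer, \emph{Connectivity of the space of ending laminations}, Duke Math. J. \textbf{150} (2009).

\bibitem{Mj1} M. Mj, \emph{Cannon--Thurston maps for surface groups}, Ann. of Math. \textbf{179} (2014).

\bibitem{Mj2} M. Mj, \emph{Ending laminations and Cannon--Thurston maps}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{MS} M. Mj and C. Series, \emph{Limits of limit sets II: geometrically infinite groups}, Geom. Topol. \textbf{21} (2017).

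\bibitem{Mosher} L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold, I}, Duke Math. J. \textbf{65} (1992).

\bibitem{Ohshika} K. Ohshika, \emph{Divergent sequences of Kleinian groups}, Geom. Topol. Monogr. \textbf{1} (1998).

\bibitem{PS} A. Parlak and H. Segerman, \emph{Drilling veering triangulations with applications to pseudo-Anosov flows}, arXiv:2610.12302.

\bibitem{Thurston} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.

\bibitem{Yoshida} K. Yoshida, \emph{Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles}, arXiv:1909.06622.

\bibitem{Zorich} A. Zorich, \emph{Explicit Jenkins--Strebel representatives of all strata of Abelian and quadratic differentials}, J. Mod. Dyn. \textbf{2} (2008).

\end{thebibliography}

\end{document}
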